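\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\diag}{\operatorname{diag}}
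\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\ #3&#4\end{pmatrix}}

\begin{document}

\title{Commensurators of thin groups containing a root element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be an absolutely almost simple algebraic group over $\Q$. We
show that a Zariski dense subgroup of $\G(\Q)$ containing a long root
element either is discrete in $\G(\R)$ or contains an arithmetic
group. For $\G$ of real rank at least two, this answers the
commensurator question of Greenberg and Shalom for all subgroups of
$\G(\Z)$ containing such an element. For example, a Zariski dense
subgroup of infinite index in $\SL_n(\Z)$, $n\ge3$, that contains a
transvection has discrete commensurator.
\end{abstract}


\maketitle

\section*{Introduction}

By theorems of Borel and Margulis, a lattice in a noncompact simple
Lie group is arithmetic exactly when its commensurator is dense.
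Greenberg~\cite{gre}, for groups of hyperbolic isometries, and later
Shalom, in general, asked whether one needs to assume here that the
group is a lattice: must a discrete Zariski dense subgroup with dense
commensurator be an arithmetic lattice? The answer is positive for
finitely generated Fuchsian and Kleinian groups~\cite{gre,llr,mj}, and
any counterexample has full limit set~\cite{mj}. Following work of
Koberda and Mj~\cite{km}, it was shown by Fisher, Mj and van
Limbeek~\cite{fml} that the answer is also positive for normal
subgroups of lattices. The strength of the question is illustrated by
Brody, Fisher, Mj and van Limbeek~\cite{bfml}, who derive from a
positive answer, among other things, the conjecture of Lyndon--Ullman
and Kim--Koberda~\cite{lu,kk} on groups generated by two rational
parabolic matrices.

A natural test class consists of thin groups, that is, Zariski dense
subgroups of infinite index in an arithmetic group $\G(\Z)$. Many of
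the thin groups that arise as monodromy groups contain a transvection.
The purpose of this paper is to settle the question for all thin
groups that contain a transvection or, more generally, a long root
element, when $\G$ is absolutely almost simple and has real rank at
least two. We prove in Theorem~\ref{main} that such a group has
discrete commensurator. Nothing is assumed about finite generation,
normality, the limit set or the rate of growth. The question of
Greenberg and Shalom in its full generality is not resolved here, see
Remark~\ref{limits}.

The main step is Theorem~\ref{dense}, which holds in any rank: a
Zariski dense nondiscrete subgroup of $\G(\Q)$ containing a long root
element contains an arithmetic group. Earlier criteria of this kind,
from those of Raghunathan and Venkataramana~\cite{rag,ven1} to that of
Benoist and Miquel~\cite{bm}, start from a lattice in a horospherical
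subgroup, whereas we start from a single unipotent element. Two root
elements in general position generate a subgroup of a copy of $\SL_2$,
so most of the work concerns a nondiscrete group
$\Delta\subset\SL_2(\Q)$ generated by two parabolic matrices. We count
the elements of $\Delta$ that have denominator $d$ and bounded real
norm. The count is bounded from below using a $p$-adic form of the
entropy method of Hochman~\cite{hoc} and Hochman--Solomyak~\cite{hs},
see Propositions~\ref{entropy} and~\ref{count}. It is bounded from
above in Proposition~\ref{gap}, using the equidistribution of Hecke
points proved by Clozel, Oh and Ullmo~\cite{cou}. We show in
Theorem~\ref{two} that the two bounds are compatible only if $\Delta$
contains an arithmetic group. The triangular matrices obtained in this
way from different copies of $\SL_2$ then produce a horospherical
lattice. Finally, to pass from the commensurator to the group itself
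we use the recent theorem of Shalom, Venkataramana and
Willis~\cite{svw} on commensurated subgroups.

\section{Entropy of $p$-adic contractions}

For a real $2$ by $2$ matrix $g$ we denote by $\|g\|$ its operator
norm. If $g$ is rational, $\den(g)$ is the least common denominator of
its entries. We put
$$
u_s=\mat1s01,\qquad v_r=\mat10r1.
$$
The letter $C$ stands for positive constants that may change from line
to line.

Let $S$ be a finite set of primes and $\OO=\prod_{p\in S}\Z_p$. For
each $p\in S$ fix a basis of $\Q_p^2$, not necessarily the standard
one. Whenever a vector or a matrix is considered over $\Q_p$, we write
it in this basis and denote by $|\cdot|_p$ the largest absolute value
of its entries. For $g\in\SL_2(\Z[S^{-1}])$ the numbers $\den(g)$ and
$\prod_{p\in S}|g|_p$ agree up to a bounded factor.

Let $\Sigma_p$ be the set of $g\in\SL_2(\Q_p)$ such that
$|g_{21}|_p<|g_{22}|_p=|g|_p$. It is a semigroup on which $|\cdot|_p$
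is multiplicative. It acts on $\Z_p$ by M\"obius transformations, and
\begin{equation}\label{ediff}
g(z)-g(z')=\frac{z-z'}{(g_{21}z+g_{22})(g_{21}z'+g_{22})}.
\end{equation}
Thus $g$ multiplies all distances in $\Z_p$ by $|g|_p^{-2}$.

\begin{definition}\label{system}
Let $N=\prod_{p\in S}N_p$, where $N_p>1$ is a power of $p$. A nonempty
finite set $B\subset\SL_2(\Q)$ is a \emph{contracting system of ratio}
$N$ if
\begin{itemize}
\item[(i)] $b\in\Sigma_p$ and $|b|_p^2=N_p$ for all $b\in B$ and
$p\in S$;
\item[(ii)] different words of the same length in the alphabet $B$
represent different elements of $\PSL_2(\Q)$;
\item[(iii)] for each $p\in S$ the elements of $B$ have no common
fixed point in $\mathbb P^1(\Q_p)$.
\end{itemize}
\end{definition}

Fix such a system and put $h=\log|B|$. Let $b_1,b_2,\dots$ be
independent and uniformly distributed on $B$, and put
$$
W_n=b_1\cdots b_n,\qquad X=\lim_nW_n(0)\in\OO.
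$$
For each $n$ we have $X=W_n(X')$, where $X'$ is independent of $W_n$
and has the same distribution as $X$. Write $[z]_k$ for the residue of
$z\in\OO$ modulo $N^k$, write $H$ for Shannon entropy, and put
$e_k=H([X]_k)$. For $J\subset S$ the set $B$ is also a contracting
system of ratio $N_J=\prod_{p\in J}N_p$, and we denote the
corresponding entropies by $e^J_k$.

By \eqref{ediff}, $[X]_k$ is a function of $W_k$, and given $W_k$ the
residue of $X$ modulo $N_J^{k+m}$ has entropy $e_m^J$. By concavity of
entropy it follows that
\begin{equation}\label{econc}
H\big(X\bmod N_J^{k+m}\ \big|\ [X]_k=\xi\big)\ge e^J_m
\quad\text{for every value $\xi$ of }[X]_k.
\end{equation}
In particular $e_{k+m}\ge e_k+e_m$, so
$$
\alpha:=\lim_k\frac{e_k}k=\sup_k\frac{e_k}k\le\min\{h,\log N\}.
$$
We want to show that this is an equality. The argument follows the
scheme of \cite{hoc,hs}. In the present setting the inverse theorem of
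\cite{hoc} can be replaced by compactness.

\begin{lemma}\label{residual}
If $S\ne\emptyset$ and $\alpha<h$, then there exist an integer $L\ge1$
and $\eta>0$ such that
$$
H\big([X]_{n+Ln}\ \big|\ [X]_n,X'\big)\ge\eta n\quad\text{for all }n\ge1.
$$
\end{lemma}

\begin{proof}
Fix $p\in S$. The support of the $p$-component of $X$ is invariant
under $B$. By (iii) it has more than one point, and as the elements of
$B$ are injective contractions, it is infinite. So there are three
disjoint balls $D_1,D_2,D_3\subset\Z_p$, each containing this
component with probability at least $\beta>0$.

Let $w\ne w'$ be in $B^n$ and put $g=w^{-1}w'$. In the standard basis
the numerators and denominators of the entries of $g$ are at most
$C^n$. As $g$ is not scalar, its $p$-adic distance from the scalar
matrices is at least $C^{-n}$. For $z\in\Z_p$ we have
$$
N_p^n\,|w(z)-w'(z)|_p=|g_{21}z^2+(g_{22}-g_{11})z-g_{12}|_p.
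$$
By Lagrange interpolation, for any $z_i\in D_i$ one of the three
numbers $|w(z_i)-w'(z_i)|_p$ is at least $C^{-n}$. Hence there is $L$
such that, whenever $z_1,z_2,z_3\in\OO$ have their $p$-components in
$D_1,D_2,D_3$, the residues $[w(z_i)]_{n+Ln}$ determine $w\in B^n$.

Put $\varphi(z)=H([W_n(z)]_{n+Ln}\mid[X]_n)$. For such $z_i$ we get
$$
\varphi(z_1)+\varphi(z_2)+\varphi(z_3)\ge H(W_n\mid[X]_n)
=nh-e_n\ge(h-\alpha)n.
$$
Therefore $\varphi\ge(h-\alpha)n/3$ everywhere over one of the three
balls. The entropy in the lemma is the expectation of $\varphi(X')$,
so we can take $\eta=\beta(h-\alpha)/3$.
\end{proof}

\begin{proposition}\label{entropy}
For every contracting system we have $\alpha=\min\{h,\log N\}$.
\end{proposition}

\begin{proof}
We use induction on $|S|$, the case $S=\emptyset$ being trivial.
Assume $\alpha<h$, and let $L$ and $\eta$ be as in
Lemma~\ref{residual}. Fix $m\ge1$ and let $n$ be large.

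For $z\in\OO$ represent $[z]_k$ by an integer $z_k\in[0,N^k)$, and
call the residue of $(z-z_k)/N^k$ modulo $N^m$ the $k$th \emph{block}
of $z$. For $m\le k<Ln$ let $Z_k$ be the $k$th block of $X'$, and let
$Y_k$ and $T_k$ be the $(n+k)$th blocks of $X$ and of $W_n(X'_k)$,
respectively. Writing $w=W_n$, let $I$ be the pair formed by the unit
$N^nw_{22}^2\in\OO$ and the element $w_{21}/w_{22}\in\OO$, both taken
modulo $N^m$. Denote by $\FF_k$ the finite partition generated by
$[X']_k$, $[X]_{n+k}$ and $I$. Then \eqref{ediff} gives
\begin{equation}\label{elin}
Y_k=T_k+\lambda_kZ_k\quad\text{in }\Z/N^m\Z,
\end{equation}
where $\lambda_k$ is a unit which is constant on the atoms of $\FF_k$.
The variables $[X]_{n+k}$, $I$ and $T_k$ are functions of $W_n$ and
$[X']_k$. Therefore on each atom of $\FF_k$ the variables $T_k$ and
$Z_k$ are independent, and the distribution of $Z_k$ is its
conditional distribution given $[X']_k$.

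Choose $k\in[m,Ln)$ uniformly, and then an atom $f$ of $\FF_k$
according to its probability. Write $H_f$ for entropy conditioned on
$f$. We have
$$
H(Z_k\mid\FF_k)=e_{k+m}-e_k,\qquad
H(Y_k\mid\FF_k)\le e_{n+k+m}-e_{n+k},
$$
and the averages over $k$ of both right hand sides tend to $\alpha m$
as $n\to\infty$. By \eqref{elin} and \eqref{econc} the random
variables $H_f(Y_k)-H_f(Z_k)$ and $H_f(Z_k)-e_m$ are nonnegative. Their
expectations therefore tend to $0$ and $\alpha m-e_m$, respectively.

On the other hand, since $H(I)\le2m\log N$, Lemma~\ref{residual}, the
chain rule and \eqref{elin} give
\begin{align*}
\eta n&\le3m\log N+\sum_{k=m}^{Ln-1}
H\big([X]_{n+k+1}\ \big|\ [X]_{n+k},X',I\big)\\
&\le3m\log N+\sum_{k=m}^{Ln-1}H(T_k\bmod N\mid\FF_k).
\end{align*}
So there is $\theta>0$, independent of $m$, such that for large $n$ we
have $H_f(T_k\bmod N)\ge\theta$ with probability at least $\theta$.

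By Markov's inequality we can now choose a pair $(k,f)$ for each large
$n$ so that this last inequality holds,
$H_f(Z_k)\le e_m+3\theta^{-1}(\alpha m-e_m+1)$, and
$H_f(Y_k)-H_f(Z_k)\to0$. Take a limit point of the corresponding
distributions of $(T_k,\lambda_kZ_k)$. We obtain independent random
elements $T$ and $Z$ of $\Z/N^m\Z$ such that $T\bmod N$ is not
constant,
\begin{equation}\label{elimit}
H(T+Z)=H(Z)\le e_m+3\theta^{-1}(\alpha m-e_m+1),
\end{equation}
and, by \eqref{econc}, $H(Z\bmod N_J^m)\ge e^J_m$ for all $J\subset S$.

By strict concavity of entropy, the equality in \eqref{elimit} means
that the distribution of $Z$ is invariant under translation by the
difference of any two values of $T$. One such difference is nonzero
modulo $N_p$ for some $p\in S$. The group it generates contains a
$p$-group of order at least $N_p^{m-1}$. Hence, with
$J=S\setminus\{p\}$,
$$
H(Z)\ge H(Z\bmod N_J^m)+(m-1)\log N_p\ge e^J_m+(m-1)\log N_p.
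$$
Compare this with \eqref{elimit}, divide by $m$, and let $m\to\infty$
along a sequence on which $p$ is constant. By the inductive assumption
we get $\alpha\ge\min\{h,\log N_J\}+\log N_p$. As $\alpha<h$, this
says that $\alpha\ge\log N$.
\end{proof}

We shall use the proposition to produce many elements of bounded real
norm.

\begin{definition}
For a subgroup $\Delta\subset\SL_2(\Q)$ put
$$
n_\Delta(d)=|\{g\in\Delta:\|g\|\le2,\ \den(g)=d\}|,
$$
and let $c(\Delta)$ be the infimum of the numbers $c\ge0$ such that
$n_\Delta(d)=O(d^{2c})$.
\end{definition}

\begin{proposition}\label{count}
Let $\Delta\subset\SL_2(\Z[S^{-1}])$ be a group containing a
contracting system $B$ of ratio $N$. Put $c=c(\Delta)$, $h=\log|B|$,
$x=2\log\max_{b\in B}\|b\|$ and $y=\log N$. Then
$$
h\le\max\{x,\ cy+x/2,\ (2c-1)y+x\}.
$$
\end{proposition}

\begin{proof}
For $J\subset S$ put $y_J=\log N_J$ and $r_J=\max\{h-y_J,0\}$. For
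$w\in B^n$ let $n_J(w)$ be the number of $w'\in B^n$ such that
$w'(0)\equiv w(0)$ modulo $N_J^n$. The expectation of
$n^{-1}\log n_J(W_n)$ equals $h-e_n^J/n$, which tends to $r_J$ by
Proposition~\ref{entropy}. This random variable is nonnegative, and
since there are only $N_J^n$ residues, it is smaller than $r_J-\eps$
with probability at most $e^{-\eps n}$. Hence it converges to $r_J$ in
probability. Given $\eps>0$, for all large $n$ we can therefore find
$B'\subset B^n$ with $|B'|\ge e^{hn}/2$ such that
\begin{equation}\label{efibre}
n_J(w)\le e^{(r_J+\eps)n}\quad\text{for all }w\in B'\text{ and }J\subset S.
\end{equation}

Consider the pairs $W,W'\in(B')^m$ such that $g=WW'^{-1}$ satisfies
$\|g\|\le2$. The ball of norm $R$ in $\SL_2(\R)$ has Haar measure
$O(R^2)$, so it can be covered by $O(R^2)$ right translates of a small
fixed neighbourhood of the identity. By the Cauchy--Schwarz inequality
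the number of our pairs is at least
\begin{equation}\label{elower}
C^{-1}|B'|^{2m}e^{-xnm}.
\end{equation}

To get an upper bound, we first show that $g$ determines
$W(0)\in\Z_p$ to within $|g|_p^{-1}$. We have $g^{-1}W=W'$, and the
second columns of $W$ and $W'$ have the same norm. So $z=W(0)$
satisfies $|g^{-1}(z,1)^t|_p=1$. If $z'\in\Z_p$ also satisfies this,
then $|z-z'|_p\,|g^{-1}(1,0)^t|_p\le1$. Since
$|g|_p=|g^{-1}|_p=\max\{1,|g^{-1}(1,0)^t|_p\}$, we get
$|z-z'|_p\le|g|_p^{-1}$, as required.

Now put $J_i=\{p\in S:N_p^{ni}\le|g|_p\}$ for $1\le i\le m$. There are
at most $(m+1)^{|S|}$ possibilities for the sequence $(J_i)_i$. As
$|g|_p\le N_p^{nm}$, we have
$\den(g)\le CN^n\exp(n\sum_iy_{J_i})$. All prime factors of $\den(g)$
lie in $S$, so the number of matrices $g$ with a given sequence is at
most
$$
C\exp\Big((2c+\eps)n\sum_iy_{J_i}\Big),
$$
with $C$ independent of $m$. Write $W=w_1\cdots w_m$ with $w_i\in B'$.
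Then $g$ and $w_1,\dots,w_{i-1}$ determine $w_i(0)$ modulo
$N_{J_i}^n$. By \eqref{efibre}, each $g$ thus comes from at most
$\exp(n\sum_i(r_{J_i}+\eps))$ pairs.

Comparing with \eqref{elower} and letting $m\to\infty$, then
$n\to\infty$ and $\eps\to0$, we obtain
$$
2h-x\le\max_{J\subset S}\,(2cy_J+r_J).
$$
The function $t\mapsto2ct+\max\{h-t,0\}$ is convex on $[0,y]$, so the
right hand side is at most $\max\{h,\,2cy,\,(2c-1)y+h\}$. This gives
the result.
\end{proof}

\section{Hecke operators and subgroups of infinite index}

In this section $G=\SL_2(\R)$, $\Lambda=\SL_2(\Z)$, and $\Delta$ is a
subgroup of $\SL_2(\Q)$ that contains $u_M$ and $v_M$ for some integer
$M\ge1$. Put $\Gamma=\Delta\cap\Lambda$, and denote by $\pi$ the
representation of $G$ on $L^2(G/\Gamma)$ by left translations. All
constants are independent of $d$.

The matrices in $\SL_2(\Q)$ with denominator $d$ form the double coset
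$\Lambda_d=\Lambda\diag(d,d^{-1})\Lambda$, which consists of
$$
D=d^2\prod_{p|d}(1+p^{-1})
$$
left cosets, and of as many right cosets. The corresponding Hecke
operator on $L^2(G/\Lambda)$ is
$(T_df)(g)=D^{-1}\sum_{\gamma\in\Lambda_d/\Lambda}f(g\gamma)$. By
\cite[Theorem~1.1]{cou}, its norm on the orthogonal complement of the
constants is $O(d^{-1/4})$.

Put $\Delta_d=\Delta\cap\Lambda_d$. For a bounded compactly supported
Borel function $w$ on $G$ define a function on $G/\Gamma$ by
$$
(P_dw)(g)=D^{-1}\sum_{\gamma\in\Delta_d}w(g\gamma).
$$
The map $P_d$ commutes with left translations.

\begin{lemma}\label{hecke}
For $w$ supported in a fixed compact set we have
$$
\|P_dw\|_2\le C\big(\|w\|_1+d^{-1/4}\|w\|_2\big).
$$
\end{lemma}

\begin{proof}
We may assume that $w\ge0$. Summing a nonnegative function over the
fibres of $G/\Gamma\to G/\Lambda$ does not decrease its $L^2$-norm.
When $\lambda$ runs through representatives of $\Lambda/\Gamma$ and
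$\gamma$ runs through $\Delta_d$, the products $\lambda\gamma$ are
distinct elements of $\Lambda_d$. So the sum of $P_dw$ over the fibres
is at most $T_d\tilde w$, where
$\tilde w(g)=\sum_{\lambda\in\Lambda}w(g\lambda)$. It remains to note
that $\tilde w$ has integral $\|w\|_1$ and that
$\|\tilde w\|_2\le C\|w\|_2$.
\end{proof}

If $\Gamma$ has infinite index, the estimate for $T_d$ does not by
itself give any cancellation in $P_dw$. The cancellation will come
from the unipotent elements of $\Gamma$.

\begin{lemma}\label{cancel}
If $w\in C_c^\infty(G)$ and $\int w\,dg=0$, then
$\|P_dw\|_2=O(d^{-1/32})$.
\end{lemma}

\begin{proof}
Let $\partial_+$ and $\partial_-$ be the left invariant vector fields
corresponding to the groups $\{u_s\}$ and $\{v_r\}$. By de Rham's
theorem $w$ is the divergence of a compactly supported vector field.
Since $G$ is unimodular and $\partial_+$, $\partial_-$,
$[\partial_+,\partial_-]$ form a basis of its Lie algebra, it follows
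that $w=\partial_+w_1+\partial_-w_2$ with $w_i\in C_c^\infty(G)$. By
symmetry it suffices to consider $w=\partial_+w_1$.

We use the coordinates $g=v_ra_tu_s$, where
$a_t=\diag(e^{t/2},e^{-t/2})$. In these coordinates
$dg=e^t\,dr\,dt\,ds$ and $\partial_+=\partial/\partial s$. Using a
partition of unity and left translations we may assume that $w_1$ is
supported in the region $|r|,|t|<1/2$. As $\Delta_du_M=\Delta_d$, the
function $P_dw$ depends only on $\sum_jw(gu_{jM})$. So we regard $P_d$
as defined on functions on $G/\langle u_M\rangle$, and
Lemma~\ref{hecke} applies to those supported in $|r|,|t|\le1$. The
function we have to deal with is then
$$
\sum_{n\ne0}f_n(r,t)\chi_n(s),\quad\text{where }
\chi_n(s)=e^{2\pi ins/M}\text{ and }\|f_n\|_{C^1}=O(|n|^{-3}).
$$
Put $\rho=d^{-1/8}$. It is enough to show that for large $d$, all
$n\ne0$ and all $f$ supported in $|r|,|t|\le1/2$ we have
\begin{equation}\label{emode}
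\|P_d(f\chi_n)\|_2\le C|n|\,\rho^{1/4}\|f\|_{C^1}.
\end{equation}

Let $\omega$ be equal to $\rho^{-3}\chi_n(s)$ for $0\le r\le\rho^2$,
$0\le t\le\rho$, and to zero elsewhere. Put $\xi=P_d\omega$. Then
$\|\omega\|_1\le C$ and $d^{-1/4}\|\omega\|_2\le C\rho^{1/2}$, so
$\|\xi\|_2\le C$. Multiplication by $u_\sigma$ on the left is given by
$$
(r,t,s)\mapsto\Big(\frac r{1+\sigma r},\ t+2\log(1+\sigma r),\
s+\frac{\sigma e^{-t}}{1+\sigma r}\Big).
$$
Let $0\le\sigma\le\rho^{-1/2}$. On the support of $\omega$, and on its
preimage, this map changes $r$ by $O(\sigma\rho^4)$, $t$ by
$O(\sigma\rho^2)$ and $s$ by $\sigma+O(\sigma\rho)$. Hence
$\|\omega(u_\sigma\cdot)-\chi_n(\sigma)\omega\|_1\le C|n|\rho^{1/2}$,
and Lemma~\ref{hecke} gives
\begin{equation}\label{eeigen}
\|\overline{\chi_n(\sigma)}\pi(u_{-\sigma})\xi-\xi\|_2\le C|n|\rho^{1/2}.
\end{equation}

Write $\pi(u_{-\sigma})=\int e^{2\pi i\sigma\tau/M}dE(\tau)$, and let
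$\xi'$ be the spectral projection of $\xi$ to the interval
$|\tau-n|\le M\rho^{1/2}$. For $\tau$ outside this interval the average
of $e^{2\pi i\sigma(\tau-n)/M}$ over $0\le\sigma\le\rho^{-1/2}$ has
modulus less than $1/2$. So by averaging \eqref{eeigen} we get
$\|\xi-\xi'\|_2\le C|n|\rho^{1/2}$. Conjugation by $a_t$ dilates the
spectrum. Since $n\ne0$, the vectors $\pi(a_t)\xi'$ and
$\pi(a_{t'})\xi'$ are therefore orthogonal for $|t-t'|>C\rho^{1/2}$.
It follows that for each $r$
\begin{equation}\label{eorth}
\Big\|\int f(r,t)e^t\pi(a_t)\xi\,dt\Big\|_2
\le C\big(\rho^{1/4}+|n|\rho^{1/2}\big)\|f\|_\infty.
\end{equation}

Finally, consider the function
$$
g\mapsto\iint f(r',t')\,\omega\big((v_{r'}a_{t'})^{-1}g\big)\,
e^{t'}dr'dt'.
$$
Its value at $(r,t,s)$ is $\chi_n(s)$ times an average of $f$ over
points within $O(\rho)$ of $(r,t)$. So it differs from $f\chi_n$ by at
most $C\rho\|f\|_{C^1}$ uniformly. Its image under $P_d$ is
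$\iint f(r,t)e^t\pi(v_r)\pi(a_t)\xi\,dr\,dt$. Now \eqref{emode}
follows from \eqref{eorth} and Lemma~\ref{hecke}.
\end{proof}

The next result may be compared with the theorem, proved recently in
\cite{ssg}, that coamenable subgroups of higher rank lattices have
finite index. We do not use that theorem.

\begin{proposition}\label{gap}
If $\Gamma$ has infinite index in $\Lambda$, then
$n_\Delta(d)\le CDd^{-1/64}$. In particular, if in addition
$\Delta\subset\SL_2(\Z[S^{-1}])$ for a finite set $S$, then
$c(\Delta)<1$.
\end{proposition}

\begin{proof}
Fix a nonnegative $w\in C_c^\infty(G)$ such that $w(g)\ge1$ for
$\|g\|\le4$, and put $F=P_dw$. Since $\Gamma\backslash\Delta_d$ embeds
into $\Lambda\backslash\Lambda_d$, we have $\|F\|_1\le\|w\|_1$. The
derivatives of $w$ along right invariant vector fields have integral
zero. So by Lemma~\ref{cancel}
\begin{equation}\label{einv}
\|\pi(g)F-F\|_2\le Cd^{-1/32}
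\end{equation}
for $g$ in any fixed compact set.

Choose a neighbourhood $V$ of the identity, contained in the ball of
norm $2$, such that the sets $V\lambda$, $\lambda\in\Lambda$, are
disjoint. Define $\varphi(z)=\int_VF(gz)\,dg$ for
$z\in\Lambda/\Gamma$. Then $\sum_z\varphi(z)\le C$, and for
$z_0=\Gamma$ we have $\varphi(z_0)\ge C^{-1}n_\Delta(d)/D$. For
$\lambda$ in a fixed finite symmetric generating set of $\Lambda$, the
Cauchy--Schwarz inequality gives
$$
|\varphi(\lambda z)-\varphi(z)|^2\le
\int_{V\lambda V^{-1}}\int_V|F(gg'z)-F(g'z)|^2\,dg'\,dg.
$$
Summing over $z$ and using \eqref{einv} we get
$\sum_z|\varphi(\lambda z)-\varphi(z)|^2\le Cd^{-1/16}$.

The Schreier graph of $\Lambda/\Gamma$ is infinite, connected and
locally finite, so for every $n$ it contains a path $z_0,\dots,z_n$
with distinct vertices. At one of these vertices $\varphi\le C/n$.
Therefore
$$
\varphi(z_0)\le C/n+C\sqrt n\,d^{-1/32},
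$$
and it remains to take $n=\lceil d^{1/32}\rceil$.
\end{proof}

\section{Groups with two parabolic generators}

Let $q$ be a rational number which is not an integer and satisfies
$|q|<4$. Denote by $\Delta_q$ the group generated by $u_1$ and $v_q$.
As $\Delta_q=\Delta_{-q}$, we assume that $q>0$. Put
$\Delta=\pm\Delta_q$, and let $S$ be the set of primes dividing the
denominator of $q$.

The matrix $u_{-1}v_q$ has trace $2-q$, which lies in $(-2,2)$ and is
not an algebraic integer. So it is elliptic of infinite order, and it
has powers $g\ne1$ arbitrarily close to $1$. The conjugates
$u_jgu_{-j}$, $j\ge1$, are distinct and have the same denominator, and
any given number of them have norm at most $2$ once $g$ is close
enough to $1$. Thus
\begin{equation}\label{eunb}
\sup_dn_\Delta(d)=\infty.
\end{equation}

Consider next the matrix
$$
a=u_1v_q=\mat{1+q}1q1.
$$
For each $\nu\in S\cup\{\infty\}$ it has an eigenvalue
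$\lambda_\nu\in\Q_\nu$ with $|\lambda_\nu|_\nu>1$. Choose a basis of
$\Q_\nu^2$ in which $a=\diag(\lambda_\nu^{-1},\lambda_\nu)$, and denote
by $\delta_\nu(g)$ the lower right entry of $g$ in this basis. For
$p\in S$ these are the bases we use to define $\Sigma_p$ and
$|\cdot|_p$. A rational matrix is called \emph{positive} if its entries
in the standard basis are positive.

The following lemma is a simple instance of a construction of Abels,
Margulis and Soifer~\cite{ams}.

\begin{lemma}\label{normal}
There is $C$ with the following property. If $n_\Delta(d)\ge1$, then
there exist a set $A\subset\Delta$ and $N=\prod_{p\in S}N_p$, with all
$N_p>1$, such that
\begin{itemize}
\item[(i)] $|A|\ge C^{-1}n_\Delta(d)$ and $C^{-1}d^2\le N\le Cd^2$;
\item[(ii)] every $g\in A$ is positive, $\|g\|\le C$, and $g\in\Sigma_p$
with $|g|_p^2=N_p$ for all $p\in S$;
\item[(iii)] the points $g(0)\in\OO$, $g\in A$, are distinct modulo $N$.
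\end{itemize}
\end{lemma}

\begin{proof}
The line fixed by $u_1$ is not an eigenline of $a$. So the translates
of either eigenline by the matrices $u_i$ are distinct. Let $g_\nu$ be
nonzero matrices over $\Q_\nu$. For each $\nu$ there is at most one
$i$ such that $u_ig_\nu$ has zero second row in the chosen basis. For
any other $i$ there is at most one $j$ with
$\delta_\nu(u_ig_\nu u_j)=0$. Hence we can find $0\le i,j\le|S|+1$
such that $\delta_\nu(u_ig_\nu u_j)\ne0$ for all $\nu$. By compactness
of unit spheres there is $\eps>0$ such that for every $g\in\Delta$ we
can choose $i,j$ in this range with
$$
|\delta_\infty(u_igu_j)|\ge\eps\|g\|\quad\text{and}\quad
|\delta_p(u_igu_j)|_p\ge\eps|g|_p\ \text{ for }p\in S.
$$

Put $g'=a^nu_igu_ja^n$, with $n$ large and independent of $g$. Then
$g'\in\Sigma_p$ and $|g|_p<|g'|_p\le C|g|_p$. As $n\to\infty$, the
matrices $\lambda_\infty^{-2n}g'$ converge, uniformly for $\|g\|\le2$,
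to $\delta_\infty(u_igu_j)$ times the Perron projection of $a$. So for
$\|g\|\le2$ we may assume that one of the matrices $\pm g'$ is
positive. Apply this to the elements counted by $n_\Delta(d)$, and
keep those for which $i$, $j$ and the numbers $|g'|_p$ take their most
frequent joint value. We get a set satisfying (i) and (ii).

Over $\Q_p$ an element $g\in\Sigma_p$ factors as
$$
g=\mat1{g(0)}01\mat{g_{22}^{-1}}00{g_{22}}\mat10{g_{21}/g_{22}}1.
$$
So if two elements $g_1,g_2$ of our set satisfy $g_1(0)\equiv g_2(0)$
modulo $N$, then $|g_1^{-1}g_2|_p=1$ for all $p\in S$. Then
$g_1^{-1}g_2$ has bounded norm and bounded denominator, so it lies in
a finite set independent of $d$. Thus (iii) holds for a subset of
comparable size.
\end{proof}

We also need a supply of integral matrices. Fix an integer $M\ge1$
such that $M/q\in\Z$ and, for each $p\in S$, the matrices $u=u_M$ and
$v=v_M$ are congruent to $1$ modulo $p$ in the chosen basis. Then
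$u,v\in\Delta\cap\Sigma_p$ and $|u|_p=|v|_p=1$. Put
$$
\Theta=\{u^iv^ju:i,j\ge1,\ ij\le R\},\qquad
T=\max_{\gamma\in\Theta}\|\gamma\|.
$$
The matrices $u$ and $v$ map the real interval $(0,\infty)$ to disjoint
subintervals, and none of the words $u^iv^ju$ is an initial segment of
another. So the intervals $\gamma(0,\infty)$, $\gamma\in\Theta$, are
disjoint. We have $|\Theta|\ge R\log R-R$ and $T=O(R)$. We can
therefore fix $R\ge2$ such that
\begin{equation}\label{ehalf}
|\Theta|=T^{2\kappa}\quad\text{with}\quad\kappa>1/2.
\end{equation}
This is a form of Beardon's theorem~\cite{bea} that a nonelementary
Fuchsian group with a parabolic element has critical exponent greater
than $1/2$.

\begin{lemma}\label{free}
If $A$ is as in Lemma~\ref{normal} and $k\ge1$, then $B=\Theta^kA$ is a
contracting system of ratio $N$ with $|\Theta|^k|A|$ elements.
\end{lemma}

\begin{proof}
Condition (i) of Definition~\ref{system} is clear. Consider a product
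$\gamma_1g_1\cdots\gamma_ng_n$ with $\gamma_i\in\Theta^k$ and
$g_i\in A$. By positivity it maps $(0,\infty)$ into
$\gamma_1(0,\infty)$, and this determines $\gamma_1$. After cancelling
$\gamma_1$, the image of $0\in\OO$ modulo $N$ determines $g_1$.
Continuing in this way we recover all the factors. This gives (ii) and
the formula for $|B|$.

If $B$ had a common fixed point, then all elements of $\Theta$ would
take the same value at some point $z$. Comparing $uvu$ with $u^2vu$ and
with $uv^2u$ we would find that $vu(z)$ is fixed by both $u$ and $v$,
which is impossible.
\end{proof}

We can now combine the results of the first two sections.

\begin{theorem}\label{two}
For $q\in\Q\setminus\Z$ with $|q|<4$, the group $\Delta_q$ contains a
subgroup of finite index in $\SL_2(\Z)$. It also contains an upper
triangular matrix whose diagonal entries are different from $\pm1$.
\end{theorem}

\begin{proof}
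Put $c=c(\Delta)$ and apply Proposition~\ref{count} to the systems of
Lemma~\ref{free}. For these systems
$$
h\ge\log n_\Delta(d)+2\kappa k\log T-C,\qquad
x\le2k\log T+C,\qquad|y-2\log d|\le C.
$$
If $c=0$, the proposition gives $h\le x$, and for $k=1$ this
contradicts \eqref{eunb}. So $c>0$.

Assume that $c<1$, and fix $0<\tau<\min\{c,1-c\}$. Let $d\to\infty$
along a sequence such that $\log n_\Delta(d)/(2\log d)\to c$, and take
$k=\lfloor\tau\log d/\log T\rfloor$. Dividing by $2\log d$ we get in
the limit
$$
c+\kappa\tau\le\max\{\tau,\ c+\tau/2,\ 2c-1+\tau\}=c+\tau/2.
$$
This contradicts \eqref{ehalf}. Hence $c\ge1$. By
Proposition~\ref{gap} the group $\Delta\cap\SL_2(\Z)$ has finite index
in $\SL_2(\Z)$, and so does $\Gamma=\Delta_q\cap\SL_2(\Z)$.

Suppose that all upper triangular matrices in $\Delta_q$ have diagonal
entries $\pm1$. Let $e$ be the first standard basis vector. Then every
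line contains at most two points of the orbit $\Delta_qe$. As $\Gamma$
has finitely many orbits on $\mathbb P^1(\Q)$, it has finitely many
orbits on $\Delta_qe$, so the vectors in $\Delta_qe$ have bounded
denominators. But $e$ is not an eigenvector of $a$, so
$|a^ne|_p\to\infty$ for $p\in S$. This contradiction proves the second
statement.
\end{proof}

\begin{remark}
The triangular matrix and $u_1$ generate a nonabelian solvable group,
so $\Delta_q$ is not free, as conjectured in \cite{lu,kk}. Nonfreeness
was checked for small numerators in \cite{kk}, and arithmeticity for a
number of parameters in \cite{dfh}. In \cite{bfml} arithmeticity is
deduced for all $q$ as above from a positive answer to the question of
Greenberg and Shalom.
\end{remark}

\section{Commensurators and root elements}

Let $\G\subset\SL_m$ be a connected absolutely almost simple algebraic
group over $\Q$ with Lie algebra $\g$, and put
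$\G(\Z)=\G\cap\SL_m(\Z)$. By a \emph{long root element} we mean an
element $\exp X$, where $X\in\g(\Q)$ is conjugate under $\G(\C)$ to a
root vector $X_\theta$ for the highest root $\theta$. In $\SL_n$ and
$\Sp_{2n}$ these are the transvections. The group $\G$ need not be
split. For example, in an isotropic unitary group the long root
elements are the unitary transvections.

The commensurator of $\Gamma\subset\G(\R)$ is the group of all
$g\in\G(\R)$ such that $\Gamma\cap g\Gamma g^{-1}$ has finite index in
both $\Gamma$ and $g\Gamma g^{-1}$. The main result of the paper reads
as follows.

\begin{theorem}\label{main}
Assume that $\G$ has real rank at least two. Let
$\Gamma\subset\G(\Z)$ be a Zariski dense subgroup containing a long
root element. Then either $\Gamma$ has finite index in $\G(\Z)$, or
its commensurator in $\G(\R)$ is discrete.
\end{theorem}

We deduce it from a statement in which there is no restriction on the
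rank.

\begin{theorem}\label{dense}
Let $\Delta\subset\G(\Q)$ be a Zariski dense subgroup containing a
long root element. If $\Delta$ is not discrete in $\G(\R)$, then it
contains a subgroup of finite index in $\G(\Z)$.
\end{theorem}

We shall use the theorem on unipotent generators due to Tits,
Vaserstein, Raghunathan and Venkataramana, in the following two forms.
Let $U^+$ and $U^-$ be the unipotent radicals of two opposite proper
parabolic $\Q$-subgroups of $\G$.
\begin{itemize}
\item[(a)] If $\G$ has real rank at least two, then subgroups of
finite index in $U^+(\Z)$ and $U^-(\Z)$ generate a subgroup of finite
index in $\G(\Z)$, see \cite{rag,ven1,ven2}.
\item[(b)] If the parabolic subgroups are minimal and $p$ is a prime,
then subgroups of finite index in $U^+(\Z[1/p])$ and $U^-(\Z[1/p])$
generate a subgroup of finite index in $\G(\Z[1/p])$, see
\cite{rag,ven1}.
\end{itemize}

Let us also recall some standard properties of highest root vectors.
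Normalize $X_{\pm\theta}$ so that they belong to an
$\mathfrak{sl}_2$-triple, and the invariant form on $\g$ so that
$\langle X_\theta,X_{-\theta}\rangle=1$. Let $X$ be conjugate to
$X_\theta$. The stabilizer of the line $\C X$ is a parabolic subgroup.
Denote its unipotent radical by $U_X$. By the Bruhat decomposition,
the conjugates $Y$ of $X$ with $\langle X,Y\rangle=1$ form one orbit of
$U_X$. So each such pair $(X,Y)$ is conjugate to
$(X_\theta,X_{-\theta})$. In particular $X$, $Y$ and $H=[X,Y]$ form an
$\mathfrak{sl}_2$-triple, and $U_X$ and $U_Y$ are opposite. The Lie
algebra of $U_X$ is $\g_1\oplus\g_2$, where $\g_j$ is the eigenspace of
$\ad H$ with eigenvalue $j$, and $\g_2=\C X$.

The next lemma obtains a horospherical lattice from commutators of
triangular elements. Arguments of this type are familiar from
\cite{sv}.

\begin{lemma}\label{horo}
Let $\Delta$ be as in Theorem~\ref{dense}, not discrete, and let
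$\exp X\in\Delta$ be a long root element. Then for some prime $p$ the
group $\Delta$ contains a subgroup of finite index in $U_X(\Z[1/p])$.
\end{lemma}

\begin{proof}
The Lie algebra of the closure of $\Delta$ in $\G(\R)$ is nonzero, and
by Zariski density it is an ideal. So this closure contains the
identity component of $\G(\R)$. The function
$q(g)=\langle X,\Ad(g)X\rangle$ is a nonzero regular function on $\G$
with $q(1)=0$. Therefore the set
$$
\Delta^*=\{g\in\Delta:0<|q(g)|<1\}
$$
is dense in a nonempty open subset of $\G(\R)$, and hence Zariski dense.

Whenever $q(g)\ne0$, put $Y_g=q(g)^{-1}\Ad(g)X$ and $H_g=[X,Y_g]$. For
$g\in\Delta^*$ we get a homomorphism $\phi_g\colon\SL_2\to\G$ defined
over $\Q$ such that
$$
\phi_g(u_1)=\exp X,\qquad\phi_g(v_{q(g)})=g(\exp X)g^{-1}.
$$
So $\phi_g(\Delta_{q(g)})\subset\Delta$. By Theorem~\ref{two}, $\Delta$
contains an element
$$
b_g=\phi_g\big(\diag(t_g,t_g^{-1})\big)\exp(s_gX),\quad\text{with }
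s_g,t_g\in\Q\text{ and }t_g\ne\pm1.
$$

Fix $g_0\in\Delta^*$. Write $U=U_X$ and $H=H_{g_0}$, and let $A$ be the
image of the diagonal torus under $\phi_{g_0}$. Let $D$ be the group
generated by $\exp X$ and all the $b_g$. As every $H_g$ is conjugate to
$H$ under $U$, we have $D\subset AU$. We claim that $D$ is Zariski
dense in $AU$. Its Zariski closure contains $\exp(\C X)$, and since
$t_g$ has infinite order, the Lie algebra of this closure contains
$H_g$ for all $g\in\Delta^*$. By Zariski density of $\Delta^*$ it
contains $H_g$ for every $g\in\G(\C)$ with $q(g)\ne0$. In particular,
it contains $H_{ug_0}=\Ad(u)H$ for all $u\in U$. Differentiating in
$u$, we see that it contains $H$ and $\g_1\oplus\g_2$. This proves the
claim.

It follows that $[D,D]$ is a Zariski dense subgroup of $U(\Q)$. Since
$U$ is unipotent, $\Delta$ therefore contains a subgroup of finite
index in $U(\Z)$. So we can choose bases of $\g_1(\Q)$ and $\g_2(\Q)$
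consisting of vectors $Z$ with $\exp Z\in\Delta$. The element $b_{g_0}$
acts on $\g_j$, $j=1,2$, as multiplication by $t^j$, where
$t=t_{g_0}$. Let $p$ be a prime with $|t|_p\ne1$. The additive group
generated by the numbers $t^{jk}$, $k\in\Z$, contains $\Z[1/p]$. Hence
$\exp(\Z[1/p]Z)\subset\Delta$ for every basis vector $Z$. The group
generated by these subgroups contains a subgroup of finite index in
$U(\Z[1/p])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
In the notation of the previous proof, $U^+=U_X$ and
$U^-=g_0U_Xg_0^{-1}$ are the unipotent radicals of opposite parabolic
$\Q$-subgroups. Since $g_0\in\Delta$, Lemma~\ref{horo} shows that
$\Delta$ contains subgroups of finite index in $U^+(\Z[1/p])$ and
$U^-(\Z[1/p])$. If $\G$ has real rank at least two, we apply (a). If it
has real rank one, then every proper parabolic $\Q$-subgroup is
minimal, and we apply (b).
\end{proof}

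\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Delta$ be the commensurator of $\Gamma$, and assume that it is
not discrete. Let $\exp X\in\Gamma$ be a long root element. The vectors
$Z=\Ad(\gamma)X$, $\gamma\in\Gamma$, span $\g(\Q)$. If $g\in\Delta$,
then a positive power of $g(\exp Z)g^{-1}$ lies in $\Gamma$, so
$\Ad(g)Z\in\g(\Q)$. Thus $\Ad(\Delta)$ consists of rational points of
the adjoint group of $\G$, and Theorem~\ref{dense} applies to it. Since
$\Delta$ contains the centre of $\G(\R)$, and isogenies map arithmetic
groups to arithmetic groups, we conclude that $\Delta$ contains a
subgroup $\Lambda$ of finite index in $\G(\Z)$.

We may assume that $\Lambda$ lies in the identity component of
$\G(\R)$. It is then an irreducible lattice in this group, and it is
not cocompact, as it contains nontrivial unipotent elements. The group
$\Gamma\cap\Lambda$ is infinite and commensurated by $\Lambda$. By
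\cite[Theorem~1]{svw}, an infinite commensurated subgroup of a
noncocompact irreducible lattice in a semisimple Lie group of real rank
at least two has finite index. (For split $\G$, in particular for
$\SL_n$ and $\Sp_{2n}$, this was proved earlier in \cite{sw}.) Hence
$\Gamma$ has finite index in $\G(\Z)$.
\end{proof}

\begin{remark}
If $\G$ has real rank one, for example if $\G(\R)=\SU(n,1)$, the first
paragraph of the last proof still applies. It shows that the
commensurator of $\Gamma$ either is discrete or contains an arithmetic
lattice. The assumption on the rank is used only in the appeal to
\cite{svw}.
\end{remark}

\begin{remark}\label{limits}
Two assumptions separate Theorem~\ref{main} from the general question
of Greenberg and Shalom in higher rank.

(i) The group has to consist of rational matrices. This provides the
action on $\OO$ and the separation used in Lemma~\ref{residual}, as
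well as the comparison with Hecke operators in Lemma~\ref{hecke}.

(ii) The group has to contain a long root element. This allows us to
work inside $\SL_2(\Q)$, where the exponent $\kappa$ in \eqref{ehalf}
exceeds the coefficient $1/2$ in Proposition~\ref{count}, however small
$\Gamma$ is in $\G(\R)$. For other unipotent elements, and for groups
without unipotent elements, we have no replacement for this
inequality.
\end{remark}

\end{document}
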